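\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[hmargin=1.25in, vmargin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\SI}{\mathcal{SI}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\lk}{lk}
\newcommand{\p}[1]{\medskip\noindent {\bf #1.}}

\title{Finiteness properties of the hyperelliptic Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the finiteness properties of the hyperelliptic Torelli group in every genus $g \geq 2$. We show that this group has a classifying space with finite $(g-2)$-skeleton, which is optimal by a theorem of Brendle, Childers, and Margalit. In particular, the group is finitely presented exactly when $g \geq 4$, and its $k$th integral homology is finitely generated exactly when $k \neq g-1$. We obtain the corresponding sharp result for the kernel of the Burau representation at $t=-1$.
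\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be a closed oriented surface of genus $g$, and fix a hyperelliptic involution $s$. The hyperelliptic Torelli group $\SI(S_g)$ consists of the mapping classes that commute with $s$ and induce the identity on $H_1(S_g)$. Each component of the hyperelliptic locus in Torelli space is a classifying space for it; see \cite{hain}. The analogous group $\SI(S_g^1)$ for a surface with one boundary component is isomorphic to $\SI(S_g) \times \Z$ \cite{sibk}.

Brendle, Margalit, and Putman proved Hain's conjecture that these groups are generated by Dehn twists about symmetric separating curves \cite{BMP}. Brendle and Margalit found relations between such twists, together with an algorithm for factoring elements that fix a symmetric nonseparating curve \cite{factor}. There are infinitely many of these twists, and one would like to know whether finitely many generators and relations suffice.

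Sometimes they do not. Mess showed that $\SI(S_2)$ is free of infinite rank \cite{mess}. Brendle, Childers, and Margalit showed for all $g \geq 2$ that $\SI(S_g)$ has cohomological dimension $g-1$ and that $H_{g-1}(\SI(S_g);\Z)$ is not finitely generated \cite{BCM}; see \cite{spiridonov} for recent work in genus three. They left open both finite generation for $g \geq 3$ and finite presentability for $g \geq 4$. We prove that their obstruction is the only one. Recall that a group is of type $\F_k$ if it has a classifying space with finite $k$-skeleton.

\begin{thm}
\label{thm:main}
Let $g \geq 2$. The group $\SI(S_g)$ is of type $\F_k$ if and only if $k \leq g-2$. In particular:
\begin{enumerate}
\item $\SI(S_g)$ is finitely generated if and only if $g \geq 3$,
\item $\SI(S_g)$ is finitely presented if and only if $g \geq 4$, and
\item $H_k(\SI(S_g);\Z)$ is finitely generated if and only if $k \neq g-1$.
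\end{enumerate}
\end{thm}

So for $g \geq 4$ both $\SI(S_g)$ and $\SI(S_g^1)$ have finite presentations whose generators are Dehn twists about symmetric separating curves. Our proof does not exhibit the relations.

\p{The Burau representation} For the braid group $B_n$ the result takes the following form.

\begin{thm}
\label{thm:burau}
Let $n \geq 5$. The kernel of the reduced Burau representation of $B_n$ at $t=-1$ is of type $\F_k$ if and only if $n \geq 2k+5$. In particular, it is finitely presented if and only if $n \geq 9$.
\end{thm}

\p{Transvections} The full Torelli group is finitely generated for $g \geq 3$ by a theorem of Johnson \cite{johnson}, and Gaifullin recently proved that its $k$th homology is finitely generated for $k \leq g-2$ \cite{gaifullin}. Gaifullin uses the complex of homologous curves to show that symplectic transvections act unipotently on these homology groups, and then applies the bounded generation of $\Sp_{2g}(\Z)$. We borrow from him the plan of treating one transvection at a time. In Section~\ref{sec:crit} we turn this plan into a criterion for type $\F_k$. The extra ingredient is the centrality of symplectic $K_2$.

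\p{Pushing an arc} The complex of homologous curves is of no help to us, since distinct disjoint symmetric nonseparating curves are never homologous. We work instead with the subgroup studied in \cite{factor}. The stabilizer in $\SI(S_g)$ of a symmetric nonseparating curve is an extension of $\SI(S_{g-1})$ by an infinitely generated free group of point pushing maps. In Section~\ref{sec:push} we show that this free group costs only finitely many cells in each dimension up to $g-2$, even though $\SI(S_{g-1})$ itself is not of type $\F_{g-2}$. In Section~\ref{sec:proof} a commutator identity in $\Sp_{2g}(\Z)$ then shows that the infinitely many $(g-2)$-cells of $\SI(S_{g-1})$ reduce to finitely many in $\SI(S_g)$. Each handle thus gains one dimension, and this is why the range is sharp.

\section{Arcs and their stabilizers}
\label{sec:arcs}

In this section we describe the groups that appear in the induction and prove two connectivity lemmas.

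\p{The setup} Let $g \geq 1$. We write $x \cdot y$ for the intersection form on $H_1(S_g)$ and $t_y$ for the transvection $v \mapsto v + (v \cdot y)y$. When $a \cdot y = 0$ we set $u_{a,y} = t_{a+y}t_a^{-1}t_y^{-1}$, so that $u_{a,y}(v) = v + (v\cdot a)y + (v \cdot y)a$. If $a \cdot y = b \cdot y = 0$, then
\begin{align}
t_{y+na} &= t_y\, u_{a,y}^n\, t_a^{n^2}, \label{eq:quad}\\
u_{b,y}^n\, u_{a,y}\, u_{b,y}^{-n} &= u_{a,y}\, t_y^{2n(a \cdot b)}. \label{eq:heis}
\end{align}
By \eqref{eq:quad}, any three of the $t_{y+na}$ generate a subgroup of finite index in the abelian group $\langle t_y, u_{a,y}, t_a\rangle$.

The quotient $\overline S_g = S_g/\langle s \rangle$ is a sphere with $2g+2$ marked points. Let $G_g$ be its pure mapping class group. This is the quotient of the pure braid group $PB_{2g+1}$ by its center, so we may identify it with the kernel of the linking number $\lk : PB_{2g+1} \to \Z$ of the first two strands.

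A'Campo proved that $PB_{2g+1}$ maps onto the level two subgroup $\Sp_{2g}(\Z)[2]$ \cite{acampo}. The induced surjection $H_1(PB_{2g+1};\Z/2) \to \Sp_{2g}(\Z)[2]/\Sp_{2g}(\Z)[4]$ is an isomorphism, as both groups have order $2^{g(2g+1)}$. So the parity of $\lk$ is determined by the image in $\Sp_{2g}(\Z)$. It is odd for the full twist, whose image is $-I$. Hence the restriction
\[ \rho : G_g \to \Sp_{2g}(\Z) \]
has an image of finite index that does not contain $-I$. The two lifts of $f \in G_g$ act on $H_1(S_g)$ by $\pm\rho(f)$, and the Birman--Hilden theorem \cite{BH} identifies $N_g = \ker \rho$ with $\SI(S_g)$.

An \emph{arc} in $\overline S_g$ joins two distinct marked points. Its preimage is a symmetric nonseparating curve, and we use the same letter for the arc and for the homology class of this curve. A simple closed curve in $\overline S_g$ is \emph{even} if it has an even number of marked points on each side, or equivalently if it lifts to two curves. A \emph{forest} is a set of arcs with disjoint interiors whose union contains no cycle, and a \emph{matching} is a set of disjoint arcs. Everything is taken up to isotopy.

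For a forest $\sigma$, let $G_\sigma$ and $N_\sigma$ be its stabilizers in $G_g$ and $N_g$; they fix each arc of $\sigma$. Let $H_\sigma \subseteq H_1(S_g)$ be the orthogonal complement of the arcs of $\sigma$. If $\sigma$ is a matching with $r$ arcs in $\overline S_{h+r}$, we denote $N_\sigma$ by $N_{h,r}$. Thus $N_{h,0} = N_h$.

Let $a$ be the standard arc joining the last two strands. The inclusion $PB_{2g-1} \to PB_{2g+1}$ restricts to $j : G_{g-1} \to G_a$, and forgetting the last two strands gives $p : G_a \to G_{g-1}$. These restrict to maps
\[ j : N_{h,r-1} \to N_{h,r}, \qquad p : N_{h,r} \to N_{h,r-1}, \qquad pj = \mathrm{id}. \]
Composing the maps $j$, we obtain a copy of $N_h$ in $N_{h,r}$. It is supported on a disk with $2h+1$ marked points that is disjoint from the matching $\sigma$. Accordingly $H_\sigma = H_1(S_h) \oplus L$, where $L$ is spanned by the arcs of $\sigma$.

\p{Point pushing} We need the description of $p$ given by Brendle and Margalit \cite{factor,sibk}, in the following form. Let $\sigma = \sigma' \cup \{a\}$ be a matching in $\overline S_g$ with fewer than $g$ arcs. Collapsing $a$ produces $\overline S_{g-1}$ with an extra point $q$, which has two preimages $q^\pm$ in $S_{g-1}$. The twist about the boundary of a neighborhood of $a$ is central in $G_\sigma$ and has a lift acting by $t_a^2$. Let $\widehat G$ be the quotient of $G_\sigma$ by this twist. There is a Birman exact sequence
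\[ 1 \to \pi_1(\overline\Omega,q) \to \widehat G \to G_{\sigma'} \to 1, \]
where $\overline\Omega$ is the complement in $\overline S_{g-1}$ of an open regular neighborhood of $\sigma'$ and the marked points. Let $\Omega \subset S_{g-1}$ be the preimage of $\overline\Omega$.

We have $H_1(S_g)/\Z a \cong H_1(S_{g-1},\{q^\pm\})$. The classes with boundary $q^+-q^-$ form an affine space $\mathbb A$ over $H_1(S_{g-1})$, on which $\widehat G$ acts through the lifts that fix $q^+$. The linear part of this action is $\pm\rho$. Let $\G$ be the subgroup of index two where the sign is positive, and let $E \leq \G$ be the preimage of $N_{\sigma'}$. Both groups meet $\pi_1(\overline\Omega)$ in $\pi_1(\Omega)$.

The image of $\pi_1(\Omega)$ in $H_1(S_{g-1})$ is $H_{\sigma'}$. A loop with class $y$ pushes $q^+$ along $y$ and $q^-$ along $-y$, so it translates $\mathbb A$ by $2y$. A symplectic map that fixes $a$ and acts trivially on $\mathbb A$ is a power of $t_a$, and it is an even power if it is trivial mod 2. This has two consequences.
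\begin{itemize}
\item[(P1)] For each $y \in H_\sigma$, some element of the kernel of $p : G_\sigma \to G_{\sigma'}$ has a lift acting by $u_{a,y}^2$.
\item[(P2)] The group $N_\sigma$ maps isomorphically to the kernel of the action on $\mathbb A$. As $E = \pi_1(\Omega) \rtimes j(N_{\sigma'})$, half the translation vector gives an isomorphism $E/N_\sigma \cong H_{\sigma'}$.
\end{itemize}

If the trees of a forest $\sigma$ in $\overline S_g$ have $e_1,e_2,\dots$ edges, we set $h(\sigma) = g - \sum \lceil e_i/2 \rceil$.

\begin{lem}
\label{lem:stab}
Let $\sigma$ be a forest with $h = h(\sigma) \geq 1$.
\begin{enumerate}
\item For some $r$, the group $N_\sigma$ maps onto $N_{h,r}$ with finitely generated free abelian kernel.
\item If $y \in H_\sigma$, then a positive power of $t_y$ lies in $\rho(G_\sigma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Collapse each tree with $e_i$ even to a marked point. In each of the $r$ other trees, collapse everything except one leaf edge. We obtain a matching $\overline\sigma$ in $\overline S_{h+r}$ and a surjection $G_\sigma \to G_{\overline\sigma}$. Its kernel is free abelian, generated by the twists around the trees with $e_i$ even.

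The preimage of a neighborhood of a collapsed tree has one boundary component. So $H_1(S_g)$ is the orthogonal sum of $H_1(S_{h+r})$ and one summand for each collapsed tree, and $H_\sigma = H_{\overline\sigma}$. A lift of an element of $G_\sigma$ acts on each extra summand by a sign. For $e_i$ odd, this is the sign by which it acts on the surviving edge. For $e_i$ even, the sign is reversed by the corresponding twist. This proves (1) and reduces (2) to the case of a matching.

For a matching, write $H_\sigma = H_1(S_h) \oplus L$. The set of $y$ satisfying (2) is invariant under $\rho(G_\sigma)$ and contains $H_1(S_h)$. Let $0 \neq y \in H_1(S_h)$ and $l \in L$, and choose $b \in H_1(S_h)$ with $y \cdot b \neq 0$. Applying the maps $u_{a,b}^2$ with $a \in \sigma$, which are available by (P1), we see that $y+nl$ satisfies (2) for infinitely many $n$. By \eqref{eq:quad}, so do $y+l$ and $l$.
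\end{proof}

\p{Two complexes} The forests in a surface with marked points are the simplices of a simplicial complex. The following proof is modeled on an argument of Hatcher and Wahl \cite[Section 7]{HW}.

\begin{lem}
\label{lem:forest}
The complex of forests in a connected oriented surface with $m$ marked points is $(m-3)$-connected.
\end{lem}

\begin{proof}
We allow each marked point to be replaced by a closed disk with a nonempty finite set of permitted endpoints on its boundary. We call the points and disks \emph{islands}. Arcs run outside the islands, and each island counts as one vertex of a forest. We induct on $m$, the cases $m \leq 2$ being clear. Let $f$ be a simplicial map from a PL sphere of dimension $n \leq m-3$ to the complex, and fix an island $w$.

Call a simplex of the sphere bad if all of its vertices map to arcs ending on $w$. Let $\tau$ be a bad simplex of maximal dimension $d$. Fuse $w$, the arcs of $f(\tau)$, and the islands at their other ends into one island, discarding the endpoints on $w$. The link of $\tau$ is an $(n-d-1)$-sphere that maps to the complex of forests for the new islands. There are at least $m-d-1$ and at most $m-1$ of these, so this map extends over a ball $B$. Replacing the star of $\tau$ by $\partial\tau * B$ changes $f$ by a homotopy and reduces the number of bad $d$-simplices. So we may assume that no arc in the image of $f$ ends on $w$.

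Choose an arc $a$ starting at $w$, and put all of the arcs in minimal position. Let $b$ be the arc in the image of $f$ that crosses $a$ closest to $w$. Let $b'$ be the arc that follows $a$ from $w$ to this crossing and then follows $b$ to one of its ends. Let $b''$ be the result of pushing $b$ along $a$ and across $w$. If $\beta$ is a simplex in the image containing $b$, then $\beta \cup \{b'\}$ and $(\beta - \{b\}) \cup \{b',b''\}$ are forests. So we may replace $b$ by $b'$ and then by $b''$, which reduces the number of crossings with $a$. Eventually $f$ lands in the star of $a$.
\end{proof}

Next, take a disk with two base points on its boundary, $n$ \emph{heavy} marked points, and $l$ \emph{light} marked points. A \emph{splitting arc} joins the base points and has a marked point on each side. Its \emph{weight} is the number of heavy points on its left. For $I \subseteq \{1,\dots,n-1\}$, let $\Delta_I$ be the complex of systems of disjoint splitting arcs whose weights are distinct and lie in $I$.

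\begin{lem}
\label{lem:split}
The complex $\Delta_I$ is $(|I|-2)$-connected.
\end{lem}

\begin{proof}
We induct on $n+l$ and may assume that $|I| \geq 2$. The complex $\Delta$ of all systems of disjoint splitting arcs is the coset complex of the maximal standard parabolic subgroups of $B_{n+l}$. Deligne proved that it is homotopy equivalent to a wedge of $(n+l-2)$-spheres \cite{deligne}. In particular it is $(|I|-2)$-connected.

Call a simplex $\tau$ of $\Delta$ bad if each of its weights either lies outside $I$ or occurs at least twice. The good link of $\tau$ consists of the simplices of its link whose weights are distinct, lie in $I$, and do not occur in $\tau$. By \cite[Corollary 2.2(a)]{HV}, it suffices to show that the good link is $(|I|-2-\dim\tau)$-connected. Suppose that $c$ elements of $I$ occur as weights in $\tau$. The good link is a join of complexes $\Delta_{I'}$, one for each strip cut out by $\tau$, and $\sum |I'| = |I|-c$. By induction it is $(|I|-c-2)$-connected. Finally $2c \leq \dim\tau+1$, and so $c \leq \dim \tau$.
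\end{proof}

\section{The finiteness criterion}
\label{sec:crit}

In this section we fix $k \geq 1$ and give a criterion for a group of type $\F_{k-1}$ to be of type $\F_k$. Every group is of type $\F_0$.

\p{The setup} Let $N$ be of type $\F_{k-1}$. Choose a $K(N,1)$-complex $Y$ and a finite connected subcomplex $A$ of dimension at most $k-1$ so that $(Y,A)$ is $(k-1)$-connected. Up to homotopy equivalence rel $A$, we can take $A$ to be the $(k-1)$-skeleton. Set
\[ M = M(N) = \pi_k(Y,A). \]
This is $N$ if $k=1$, the kernel of $\pi_1(A) \to N$ if $k=2$, and $\pi_{k-1}(A)$ if $k \geq 3$.

A subset of $M$ is \emph{closed} if it is a $\pi_1(A)$-invariant subgroup, and $\langle V \rangle$ denotes the smallest closed set containing $V$. A set is \emph{bounded} if it lies in $\langle F \rangle$ for some finite $F$. Attaching $k$-cells to $A$ along $V$ gives a $k$-connected map to $Y$ exactly when $\langle V\rangle = M$. So $N$ is of type $\F_k$ if and only if $M$ is bounded.

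A homomorphism $\alpha : N' \to N$ is induced by a based map $(Y',A') \to (Y,A)$. This gives a map $\alpha_* : M(N') \to M(N)$ with $\alpha_*\langle V\rangle \subseteq \langle \alpha_* V \rangle$. For two such maps we write $\phi \sim \psi$ if there is a finite \emph{error set} $F$ with
\[ \langle \phi(m), F \rangle = \langle \psi(m), F\rangle \quad \text{for all } m. \]
This relation respects composition. Up to $\sim$, the map $\alpha_*$ depends only on the conjugacy class of $\alpha$. Indeed, any two choices are freely homotopic, and a cellular homotopy of $A'$ meets only finitely many $k$-cells.

We say that a map $W \to Y$ of CW complexes is \emph{$k$-small} if its restriction to the $k$-skeleton is homotopic into a finite subcomplex. We will use the following facts.
\begin{itemize}
\item[(S1)] A $k$-small map remains so after precomposition with any map, or after attaching finitely many cells to $W$. Smallness can be tested after precomposition with a $k$-connected map.
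\item[(S2)] If $W \supseteq A$ and $W \to Y$ is a $k$-small extension of the inclusion, then the image of $\pi_k(W,A)$ in $M$ is bounded.
\item[(S3)] If $\alpha_*$ has bounded image, then $Y' \to Y$ is $k$-small.
\end{itemize}
The first follows from cellular approximation and homotopy extension. For the second, take a finite subcomplex containing the compressed $k$-skeleton and the track of $A$. For the third, homotope each $k$-cell of $Y'$, rel boundary, into a fixed finite subcomplex.

\p{Tame subgroups} Now suppose that we have an exact sequence
\[ 1 \to N \to G \to \Gamma \to 1 \]
with $G$ and $\Gamma$ of type $\F_\infty$. Conjugation gives maps $\phi_\gamma : M \to M$ for $\gamma \in \Gamma$, with $\phi_\gamma\phi_\delta \sim \phi_{\gamma\delta}$ and $\phi_1 \sim \mathrm{id}$. For a word $w$, we write $\phi_w$ for the composition of the maps given by its letters.

Let $\Lambda \leq \Gamma$ be finitely generated. A closed set is \emph{$\Lambda$-invariant} if it is mapped into itself by $\phi_\gamma$ for each $\gamma$ in a finite symmetric generating set. Any two choices of generators and of maps $\phi_\gamma$ give the same notion for closed sets containing a suitable finite set. We say that $\Lambda$ is \emph{tame} if every bounded set lies in a bounded $\Lambda$-invariant closed set.

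\begin{lem}
\label{lem:gen}
There is a finite set $V_0 \subseteq M$ so that the only $\Gamma$-invariant closed set containing $V_0$ is $M$.
\end{lem}

\begin{proof}
Write $\Gamma = \Phi/R$, where $\Phi$ is free of finite rank and $R$ is normally generated by finitely many relators. Lift $\Phi \to \Gamma$ to $G$. For each basis element or inverse $\gamma$, take $\phi_\gamma$ to realize conjugation by its lift. Each relator $w$ lifts to some $n_w \in N$.

Suppose that $k=1$. The group $N$ is normally generated in $G$ by a finite set, and $G$ is generated by the lifts and a finite subset of $N$. We take $V_0$ to be the union of these two finite sets.

Suppose that $k \geq 2$. The self-maps of $A$ underlying $\phi_w$ and $\phi_\gamma\phi_{\gamma^{-1}}$ are homotopic in $Y$ to the inclusion, with the base point tracing out $n_w$ and $1$, respectively. Let $V$ be the smallest invariant closed set containing the finitely many $k$-cells met by these homotopies. It suffices to show that $Q = M/V$ is finitely generated under the actions of $\pi_1(A)$ and $\Phi$.

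If $k=2$, then $\Phi$ acts on $\widetilde N = \pi_1(A)/V$, and the finitely generated group $\widetilde G = \widetilde N \rtimes \Phi$ maps onto $G$. Each $n_w$ has a lift $\tilde n_w$ so that $\tilde n_w^{-1}w$ centralizes $\widetilde N$. Let $\widetilde R$ be the normal closure of these elements, and let $Z = \widetilde R \cap \widetilde N$. Then $\widetilde R$ is a central extension of the free group $R$ by $Z$, so we have an exact sequence of $\Gamma$-modules
\[ 0 \to Z \to H_1(\widetilde R) \to H_1(R) \to 0. \]
The middle module is finitely generated, and $H_1(R)$ is finitely presented since $\Gamma$ is of type $\FP_3$. So $Z$ is a finitely generated module. Also $Q/Z$ is the kernel of $\widetilde G/\widetilde R \to G$, which is normally generated by a finite set since $G$ is finitely presented.

If $k \geq 3$, then $Q$ is a $G$-module. Its quotients $Q_i$ by finitely generated submodules form a directed system with limit zero. For a group of type $\FP_n$, cohomology in degrees at most $n$ takes such systems to systems with limit zero \cite[Theorem 1.3]{bieri}. So $\varinjlim H^*(\Gamma;H^d(N;Q_i)) = 0$ for $d < k$, and the Hochschild--Serre spectral sequence gives
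\[ \varinjlim H^k(N;Q_i)^\Gamma \cong \varinjlim H^k(G;Q_i) = 0. \]
The surjection $C_k(\widetilde Y) \to M \to Q_i$ is a cocycle, and its class is $\Gamma$-invariant by naturality. So it is a coboundary for some $i$. Then $Q_i$ is a quotient of the finitely generated module $C_{k-1}(\widetilde Y)$, and so $Q$ is finitely generated over $G$.
\end{proof}

\begin{thm}
\label{thm:crit}
Suppose that $\Gamma$ has finite index in $\Sp_{2g}(\Z)$ with $g \geq 3$, and that each transvection has a positive power generating a tame subgroup of $\Gamma$. Then $N$ is of type $\F_k$.
\end{thm}

We use two theorems about the elementary root matrices $x_\alpha(n)$. The first, due to Tavgen \cite{tavgen}, is that there is an $\ell$ so that every element of $\Sp_{2g}(\Z)$ is a product of at most $\ell$ of them. The second concerns the symplectic Steinberg group of a commutative ring $\mathcal R$. This group is generated by symbols $x_\alpha(r)$ with $r \in \mathcal R$, subject to additivity in $r$ and to the commutator formula for each pair of roots $\alpha \neq -\beta$. Lavrenov proved that for $g \geq 3$ and every $\mathcal R$ the kernel of its map to $\Sp_{2g}(\mathcal R)$ is central \cite{lavrenov}.

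\begin{proof}[Proof of Theorem~\ref{thm:crit}]
\emph{Step 1: reduction to $\Sp_{2g}(\Z)$.} Replace $M$ by a disjoint union of copies of $M$, one for each representative $c$ of $\Sp_{2g}(\Z)/\Gamma$, and take closures in each copy separately. If $\gamma c = c'\delta$ with $\delta \in \Gamma$, let $\phi_\gamma$ map the copy $c$ to the copy $c'$ by $\phi_\delta$. We still have $\phi_\gamma\phi_{\gamma'} \sim \phi_{\gamma\gamma'}$, and the conclusion of Lemma~\ref{lem:gen} persists. A suitable power $t_y^m$ acts on each copy $c$ as a tame power of $t_{c^{-1}y}$, so $\langle t_y^m\rangle$ is tame.

Then $\langle t_y \rangle$ is tame as well. Indeed, let $V$ be a bounded $\langle t_y^m\rangle$-invariant closed set containing enough error sets. The union of the sets $\phi_{t_y}^i V$ with $0 \leq i < m$ has a bounded $\langle t_y\rangle$-invariant closure.

\emph{Step 2: the Steinberg relations.} Suppose that $\Lambda_1$ and $\Lambda_2$ are tame and that $\Lambda_2$ normalizes $\Lambda_1$. We claim that $\Lambda_1\Lambda_2$ is tame. For generators $\gamma$ of $\Lambda_1$ and $\delta$ of $\Lambda_2$ we have $\phi_\gamma\phi_\delta \sim \phi_\delta\phi_w$, where $w$ is a word in the generators of $\Lambda_1$. If a $\Lambda_1$-invariant closed set $V$ contains the error sets for these relations, then $\langle V, \phi_\delta V\rangle$ is again $\Lambda_1$-invariant. So the smallest $\Lambda_2$-invariant closed set containing $V$ is $\Lambda_1$-invariant, and it is bounded if $V$ is. This proves the claim.

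Each $x_\alpha(1)$ is a product of commuting transvections and their inverses, so root subgroups are tame. For $\alpha \neq -\beta$, let $\Lambda_{\alpha\beta}$ be the nilpotent group generated by the root subgroups for the roots $m\alpha+n\beta$ with $m,n \geq 0$. Adding these subgroups in order of decreasing $m+n$, we see that $\Lambda_{\alpha\beta}$ is tame.

From now on, words are in the letters $x_\alpha(\pm 1)$, and a \emph{syllable} is a power of a letter. Write $w \equiv_V w'$ if $\langle \phi_w(m),V\rangle = \langle \phi_{w'}(m),V\rangle$ for all $m$. For any words $u$ and $v$,
\begin{equation}
\label{eq:prefix}
w \equiv_V w' \quad \Longrightarrow \quad uwv \equiv_{\phi_u V} uw'v.
\end{equation}
Let $V$ be a bounded $\Lambda_{\alpha\beta}$-invariant closed set containing the error sets for a finite presentation of $\Lambda_{\alpha\beta}$ and for free cancellations. By \eqref{eq:prefix} we have $w \equiv_V 1$ for \emph{every} word $w$ in the letters of $\Lambda_{\alpha\beta}$ that represents the identity. We enlarge the finite set $V_0$ of Lemma~\ref{lem:gen} so that $w \equiv_{V_0} 1$ for all such $\alpha$, $\beta$, and $w$. This covers all of the Steinberg relations over $\Z$.

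Let $M_n$ be the closure of the union of the sets $\phi_w V_0$, where $w$ has at most $n$ letters. By Lemma~\ref{lem:gen} the $M_n$ exhaust $M$, so every bounded set lies in one of them. Since root subgroups are tame, we have the following:
\begin{itemize}
\item[($*$)] If $V$ is bounded and $w$ ranges over the words with a bounded number of syllables, then the sets $\phi_w V$ all lie in a single $M_n$.
\end{itemize}

\emph{Step 3: centrality.} Consider the words $\kappa$ with at most $3\ell$ syllables that represent the identity. We claim that there is a $c$ so that $\kappa\gamma \equiv_{M_c} \gamma\kappa$ for all such $\kappa$ and all letters $\gamma$.

If not, choose a counterexample $(\kappa_i,\gamma_i)$ for $c=i$ and each $i \geq 1$. After passing to a subsequence, $\gamma_i$ is a fixed letter $\gamma$ and the syllables of the $\kappa_i$ follow a fixed sequence of roots. Then $(\kappa_i)$ is an element of the Steinberg group of $\mathcal R = \prod_i \Z$ that is trivial in $\Sp_{2g}(\mathcal R)$. So it commutes with $\gamma$, and this follows from finitely many applications of the Steinberg relations over $\mathcal R$. In the $i$th coordinate we obtain a derivation of $\kappa_i\gamma = \gamma\kappa_i$ in which the number of syllables is bounded independently of $i$. By Step 2, \eqref{eq:prefix}, and ($*$), there is one $n$ with $\kappa_i\gamma \equiv_{M_n} \gamma\kappa_i$ for all $i$. This contradiction proves the claim.

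Increase $c$ so that $\phi_\kappa V_0 \subseteq M_c$ for all such $\kappa$. Moving $\kappa$ past one letter at a time, we obtain
\begin{equation}
\label{eq:kappa}
\phi_\kappa M_n \subseteq M_{n+c} \quad \text{for all } n.
\end{equation}

\emph{Step 4: the $M_n$ stabilize.} For each $\gamma \in \Sp_{2g}(\Z)$ choose a word $w_\gamma$ representing it with at most $\ell$ syllables, with $w_1$ empty. For $\kappa = w_\gamma w_\delta w_{\gamma\delta}^{-1}$ we have $w_\gamma w_\delta \equiv_{M_c} \kappa w_{\gamma\delta}$, after increasing $c$ once more using \eqref{eq:prefix} and ($*$). Now $c$ is fixed.

There are finitely many words $v$ with at most $c+1$ letters. So there is a finite set $V_1 \supseteq V_0$ with $v \equiv_{V_1} w_\delta$ for each of them, where $\delta$ is the element represented by $v$. By ($*$) there is a $d \geq c$ with $\phi_{w_\gamma}V_1 \subseteq M_d$ for all $\gamma$. We claim that
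\[ \phi_{w_\gamma}\phi_w V_0 \subseteq M_{cm+d} \]
for all $\gamma$ and all words $w$ with at most $(c+1)m$ letters. This holds for $m=0$. For $m>0$, write $w = vw'$, where $v$ and $w'$ have at most $c+1$ and $(c+1)(m-1)$ letters. Then
\[ w_\gamma v w' \equiv_{M_d} w_\gamma w_\delta w' \equiv_{M_d} \kappa\, w_{\gamma\delta}w', \]
and the claim follows by induction from \eqref{eq:kappa}.

Taking $\gamma = 1$ and $m = d+1$, we find that $M_{n+1} = M_n$ for $n = cm+d$. So $M_n$ is invariant and equals $M$. Thus $M$ is bounded.
\end{proof}

\section{Pushing an arc}
\label{sec:push}

In this section we prove the following proposition. Note that we do not assume that either group is of type $\F_k$; this fails when $h = k+1$.

\begin{prop}
\label{prop:push}
Let $k,r \geq 1$ and $h \geq k+1$, and suppose that $N_{h,r-1}$ and $N_{h,r}$ are of type $\F_{k-1}$. Then $j_*p_* \sim \mathrm{id}$ on $M(N_{h,r})$.
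\end{prop}

We use the version of the Bieri--Neumann--Strebel--Renz invariants due to Farber, Geoghegan, and Sch\"utz \cite{FGS}. Given a complex $X$ and a nonzero character $e : \pi_1(X) \to \R$, choose a continuous height function $\eta : \widetilde X \to \R$ with $\eta(fz) = \eta(z)+e(f)$. The \emph{gain} of a homotopy in $X$ at a point is the change in $\eta$ along a lift of its track. For $X$ finite and connected, $e$ lies in $\Sigma^k(X)$ if the inclusion of the $k$-skeleton admits a cellular homotopy with positive gain everywhere. The set $\Sigma^k(X)$ is open. The main theorem of \cite{FGS} states that a regular abelian cover of $X$ is homotopy equivalent to a complex with finite $k$-skeleton if and only if all nonzero characters of its deck group lie in $\Sigma^k(X)$.

Two ideas below have precedents. Meier, Meinert, and VanWyk \cite{MMV} computed such invariants using central elements of cell stabilizers. Ershov--He \cite{EH} and Church--Ershov--Putman \cite{CEP} used the symplectic group to move a character into a convenient position. The difficulty here is that our central elements will not lie in the group whose invariant we want.

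\p{The setup} We use the notation of Section~\ref{sec:arcs}, with $N_\sigma = N_{h,r}$. Write $\Gamma = \rho(G_{\sigma'}) = \G/E$ and $H = H_{\sigma'} = H_1(S_h) \oplus L$. Over a classifying space for $G_{\sigma'}$ there is a bundle with fiber $\Omega$ whose total space has fundamental group $\G$. Passing to $\Gamma$-covers, we obtain a $\Gamma$-equivariant bundle of aspherical simplicial complexes
\[ \Omega \to X \to Y, \qquad \pi_1(X) = E, \quad \pi_1(Y) = N_{h,r-1}. \]
For a finite subcomplex $K \subset Y$, let $X_K$ be its preimage and let $Z_K$ be the $k$-skeleton of $X_K$.

Let $A$ be as in Section~\ref{sec:crit}. Call a finite complex $K \supseteq A$ \emph{admissible} if $(K,A)$ is $(k-1)$-connected. A classifying space with $(k-1)$-skeleton $A$ is exhausted by admissible subcomplexes. So, after attaching countably many mapping cylinders to $Y/\Gamma$, we may assume that $Y$ contains $A$ and is exhausted by admissible subcomplexes.

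By (P2), a nonzero character $e : H \to \R$ is a character of $E$. We say that $e$ is \emph{$k$-pushable} if for every finite $K$ the inclusion of $Z_K$ extends to a homotopy $Z_K \times [0,\infty) \to X$ that stays in a compact set and whose gain tends uniformly to infinity. This does not depend on the model for $X$, and the set of such characters is $\Gamma$-invariant. Every nonzero character is $0$-pushable.

For finite subcomplexes $K$ and $K'$ and $c \in \R$, we write $K \rightsquigarrow_c K'$ if there is a finite subcomplex $K^*$ with the following property. For every $B$, there is a homotopy of $Z_K$ in $X_{K^*}$ under which each point either
\begin{itemize}
\item ends in $Z_{K'}$ with gain at least $c$, or
\item has gain at least $B$.
\end{itemize}
If $K \rightsquigarrow_c K'$ and $K' \rightsquigarrow_{c'} K''$ within $K^*$, then $K \rightsquigarrow_{c+c'} K''$ within $K^*$. To see this, first choose the second homotopy, with threshold $B-c$, and extend it to all of $X_{K^*}$. Its gain is at least $-C$ for some $C$. Then choose the first homotopy with threshold $B+C$.

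\begin{lem}
\label{lem:slide}
Let $e$ be a nonzero character of $H$.
\begin{enumerate}
\item If $K$ is admissible, then $K \rightsquigarrow_{-C} A$ within $K$ for some $C$.
\item If $A \rightsquigarrow_1 A$ within $K^*$, then $e \in \Sigma^k(X_K)$ for all admissible $K \supseteq K^*$.
\item The character $e$ is $k$-pushable if and only if $A \rightsquigarrow_1 A$. In this case there is an admissible $K_0$ and a neighborhood of $e$ that lies in $\Sigma^k(X_K)$ for all admissible $K \supseteq K_0$. In particular, the set of $k$-pushable characters is open.
\end{enumerate}
\end{lem}

\begin{proof}
A fixed homotopy of a finite complex has bounded gain, and cellular approximation in $X_K$ changes gains by a bounded amount. So for (1) we may replace $K$ by a finite complex, homotopy equivalent rel $A$, with $(k-1)$-skeleton $A$. After a homotopy, all of $Z_K$ lies over $A$ except for finitely many disjoint $k$-balls, each of which projects by the characteristic map of a $k$-cell. Over such a cell the bundle pulls back to $D^k \times \Omega$. After another homotopy, the outer half of the ball lies over $\partial D^k$ and the inner half is $D^k \times \{*\}$.

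Choose a loop in $\Omega$ on which $e$ is positive. Drag the inner half $n$ times around this loop, and stretch the outer half along behind it in $\partial D^k \times \Omega$. The gain on the inner half tends to infinity with $n$. The outer half stays over $A$, with gain bounded below independently of $n$. This proves (1).

For (2), follow (1) by sufficiently many copies of $A \rightsquigarrow_1 A$. This gives a homotopy of $Z_K$ in $X_K$ whose gain is as large as we like.

For (3), if $e$ is $k$-pushable then $A \rightsquigarrow_1 A$ by definition. The converse follows from (2), since the homotopy in the definition of $\Sigma^k(X_K)$ can be iterated. For the same reason, every character in the open set $\Sigma^k(X_{K_0})$ satisfies $A \rightsquigarrow_1 A$ within $K_0$. The remaining statements now follow from (2).
\end{proof}

\p{Rational characters} Let $x \in H - L$, and consider the character $e_x(y) = y \cdot x$. Let $\Gamma_x$ be the stabilizer of $x$ in $\Gamma$ and let $\G_x \leq \G$ be its preimage. For $f \in \G_x$ and $\alpha \in \mathbb A$, the number
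\[ \chi(f) = \tfrac12\, (f\alpha - \alpha) \cdot x \]
does not depend on $\alpha$. So $\chi$ is a character of $\G_x$ extending $e_x$. We choose $\eta$ to be equivariant for $\chi$, so that translating a homotopy by an element of $\Gamma_x$ preserves its gain. For $\gamma \in \Gamma_x$ set
\[ \lambda(\gamma) = \inf\{ c \geq 0 : \gamma A \rightsquigarrow_{-c} A \}. \]
This is finite by Lemma~\ref{lem:slide}(1), and $\lambda(\gamma\delta) \leq \lambda(\gamma)+\lambda(\delta)$.

\begin{lem}
\label{lem:sublinear}
Suppose that a positive power of $\gamma \in \Gamma_x$ is a product of powers of commuting transvections $t_y$ with $y \in H \cap x^\perp$. Then $\lambda(\gamma^n) = o(n)$.
\end{lem}

\begin{proof}
Set $\|\gamma\| = \lim (\lambda(\gamma^n)+\lambda(\gamma^{-n}))/n$. This is invariant under conjugation in $\Gamma_x$, homogeneous, and subadditive on commuting elements. By homogeneity it extends to all matrices with a power in $\Gamma_x$. By Lemma~\ref{lem:stab}(2), these include $t_y$ and $u_{a,y}$ for $a,y \in H \cap x^\perp$. We must show that $\|t_y\| = 0$.

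Suppose first that there are $a,b \in H$ orthogonal to both $x$ and $y$ with $a \cdot b \neq 0$. By \eqref{eq:heis}, the element $u_{a,y}t_y^n$ is $\Gamma_x$-conjugate to $u_{a,y}$ for arbitrarily large $n$. So $n\|t_y\| \leq 2\|u_{a,y}\|$ for these $n$, and $\|t_y\|=0$.

Such $a$ and $b$ exist unless $h=2$ and $x$ and $y$ are independent modulo $L$. In this case $k=1$, so $A$ is a point and $X_A = \Omega$. Write $y = y_0+l$ with $y_0 \in H_1(S_h)$ and $l \in L$. Every nonzero class in $H_1(S_h;\Z/2)$ is represented by a lift of an even curve, and $\Sp_{2h}(\Z)[2]$ is transitive on the primitive vectors with a given reduction mod 2. So $y_0$ is a multiple of the class of a lift of an even curve $c \subset \overline\Omega - \{q\}$.

The element $T_c^{2n}$ lies in $\G_x$ and in the kernel of $\chi$. Let $\gamma_n$ be its image in $\Gamma_x$. Parallel transport from $X_{\gamma_n A}$ to $X_A$ is given by the $2n$th power of the twist about the two lifts of $c$ in $\Omega$. Since $y_0 \cdot x = 0$, these two curves lift to closed curves in the cyclic cover of $\Omega$ defined by $e_x$. The lifted multitwist preserves an annulus around each of them and is the identity elsewhere, so it changes heights by an amount bounded independently of $n$. Thus $\lambda(\gamma_n)$ is bounded, and $\|t_{y_0}\|=0$.

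Finally, choose $b \in H \cap x^\perp$ with $y_0 \cdot b \neq 0$. Conjugating by powers of $u_{l,b}$, we find that $\|t_{y_0+nl}\|=0$ for infinitely many $n$. By \eqref{eq:quad}, $\|t_y\|=0$.
\end{proof}

\begin{lem}
\label{lem:rational}
Suppose that all nonzero characters of $H$ are $(k-1)$-pushable. There is a nonempty finite set $\mathcal C \subset H - L$ so that $e_x$ is $k$-pushable whenever $c \cdot x \neq 0$ for all $c \in \mathcal C$.
\end{lem}

The idea is to raise $Z_A$ to height $R$ with multitwists. This moves it far away in $Y$, but by Lemma~\ref{lem:sublinear} we can bring it back while losing only $o(R)$.

\begin{proof}
\emph{Step 1: the multitwists.} Replace $q$ by a boundary circle. Regard the $2h+2$ marked points outside $\sigma'$ as heavy points and the arcs of $\sigma'$ as light points. A pure braid group is the product of its center and its central quotient, so $E$ acts on the complex $\Delta_I$ with $I = \{2,4,\dots,2h\}$. Since $h \geq k+1$, this complex is $(k-1)$-connected by Lemma~\ref{lem:split}. Let $\widetilde Z$ be the preimage of $Z_A$ in $\widetilde X$. After subdividing $Z_A$, we can find an $E$-equivariant simplicial map $\widetilde Z \to \Delta_I$.

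Each simplex $\zeta$ of $\widetilde Z$ now determines a decomposition of the disk into strips. The boundaries of the strips are even curves $c_1,\dots,c_m$. Together they bound a subsurface of $\overline\Omega$ that contains $q$ and lifts homeomorphically to $\Omega$. Let $P$ be the lift containing $q^+$, with oriented boundary curves $\tilde c_i$. The classes of the $\tilde c_i$ sum to zero. They lie in $H - L$, because each strip contains some but not all of the heavy points. As $E$ acts trivially on $H$ and cocompactly on $\widetilde Z$, only finitely many classes arise in this way. These form the set $\mathcal C$.

Let $x$ be as in the statement. Choose an integer $Q \neq 0$ divisible by $2(c \cdot x)$ for all $c \in \mathcal C$, and set
\[ z_\zeta = \prod T_{c_i}^{n_i}, \qquad n_i = \frac{Q}{\tilde c_i \cdot x}. \]
This is a square, so it lies in $\G$. Its linear part is $v \mapsto v + 2\sum n_i (v \cdot \tilde c_i)\tilde c_i$, which fixes $x$ because $\sum \tilde c_i = 0$. So $z_\zeta \in \G_x$. The symmetric tensor $\sum n_i \tilde c_i \otimes \tilde c_i$ contracts to zero with $x$, and so it is a rational combination of tensors $y \otimes y$ with $y$ in the span of the $\tilde c_i$ and orthogonal to $x$. Hence Lemma~\ref{lem:sublinear} applies to the image of $z_\zeta$ in $\Gamma_x$.

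A path $\alpha$ from $q^-$ to $q^+$ starts in $s(P)$ and ends in $P$, so
\[ \chi(z_\zeta) = \frac12 \sum n_i \big(\alpha \cdot \tilde c_i - \alpha \cdot s(\tilde c_i)\big)(\tilde c_i \cdot x) = \frac Q2 \big(\alpha \cdot \partial P - \alpha \cdot \partial s(P)\big) = \pm Q. \]
The sign depends only on orientation conventions, and we choose the sign of $Q$ so that $\chi(z_\zeta) \geq 1$. Finally, $z_{f\zeta} = fz_\zeta f^{-1}$ for $f \in E$. If $\zeta \subset \zeta'$, then $z_\zeta$ and $z_{\zeta'}$ commute, since their strips are nested.

\emph{Step 2: going up.} Let $R$ be a large integer. In what follows, $C$ is a constant and $K$ is an admissible subcomplex. We will enlarge them finitely many times, and they never depend on $R$.

A point $v \in \widetilde Z$ has coordinates $b_\zeta(v)$ in the barycentric subdivision, and the $\zeta$ with $b_\zeta(v) \neq 0$ form a chain. Set
\[ \delta(v) = \prod_\zeta z_\zeta^{\lfloor R\, b_\zeta(v) \rfloor}. \]
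Subdivide the barycentric subdivision equivariantly so that each $b_\zeta$ varies by at most $1/R$ on each new simplex. On the new vertices, define an $E$-equivariant map to $\widetilde X$ by $v \mapsto \delta(v)v$. Fix a finite union of original simplices whose $E$-translates cover $\widetilde Z$. For adjacent new vertices $v$ and $v'$ in this set, $\delta(v)^{-1}\delta(v')$ lies in a finite set independent of $R$. Since $\widetilde X$ is contractible, we can extend the map equivariantly, one skeleton at a time, so that each new simplex in this set with a vertex $v$ lands in the $\delta(v)$-translate of a compact set independent of $R$.

Any two equivariant maps to $\widetilde X$ are equivariantly homotopic. Also $\chi(\delta(v)) \geq R-k-1$. We thus obtain a homotopy of $Z_A$ with gain at least $R-C$, after which each new simplex $\tau$ lies over $\gamma_\tau K$. Here $\gamma_\tau \in \Gamma_x$ is the image of $\delta(v)$ for a vertex $v$ of $\tau$. For $\tau' \subset \tau$, the elements $\gamma_\tau^{-1}\gamma_{\tau'}$ lie in a finite set independent of $R$. By Lemma~\ref{lem:sublinear}, $\max_\tau \lambda(\gamma_\tau) = o(R)$.

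\emph{Step 3: raising the $(k-1)$-skeleton.} For $d = 0,\dots,k-1$ in turn, we treat each new $d$-simplex $\tau$ as follows. We may assume that it maps to the $(k-1)$-skeleton of $X_{\gamma_\tau K}$. Since $e_x$ is $(k-1)$-pushable, the $(k-1)$-skeleton of $X_K$ has a homotopy, staying in a compact set, whose gain is bounded below and tends to infinity. Apply its $\gamma_\tau$-translate to $\tau$ for a long time, tapering off near $\partial\tau$, where the gain is already large. Then extend over the higher simplices using collars.

Each of these $k$ stages enlarges $C$ and $K$ by an amount that depends neither on $R$ nor on the times used. So we can make the gain on the $(k-1)$-skeleton as large as we please, while keeping the gain at least $R-C$ everywhere and each $\tau$ over $\gamma_\tau K$. The entire homotopy so far takes place over a finite subcomplex that depends on $R$ but not on the times used.

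\emph{Step 4: coming back.} For each new $k$-simplex $\tau$, Lemma~\ref{lem:slide}(1) gives
\[ \gamma_\tau K \rightsquigarrow_{-C} \gamma_\tau A \rightsquigarrow_{-\lambda(\gamma_\tau)-1} A. \]
We may assume that $R \geq C$. Given a threshold $B$, choose homotopies realizing these composite relations for $B$, and let $-C'$ be a lower bound for their gains at all times. Run Step 3 until the $(k-1)$-skeleton has gain greater than $B+C'$. Now apply the chosen homotopy to each $\tau$, tapering off in a small collar of $\partial\tau$. Every point of $Z_A$ then either has gain at least $B$ or ends in $Z_A$ with gain at least $R-o(R)$. For large $R$ this shows that $A \rightsquigarrow_1 A$, and Lemma~\ref{lem:slide}(3) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:push}]
We first show that every nonzero character $e$ of $H$ is $k$-pushable. By induction on $k$, Lemma~\ref{lem:rational} applies. Choose $x \in H$ with $e(x) \neq 0$ and $c \cdot x \neq 0$ for all $c \in \mathcal C$. We have
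\[ e \circ t_x^n = e + n\,e(x)\,e_x, \]
and $t_x^n \in \Gamma$ for all $n$ in a nontrivial subgroup of $\Z$. As $n\,e(x) \to +\infty$, these characters converge, after positive scaling, to $e_x$. The set of $k$-pushable characters is open, is $\Gamma$-invariant, and contains $e_x$, so it contains $e$.

By Lemma~\ref{lem:slide}(3) and the compactness of the sphere of characters, $\Sigma^k(X_K)$ contains all nonzero characters of $H$ for every sufficiently large admissible $K$. Let $\widehat Y$ be the $H$-cover of $X$. By (P2) it is a $K(N_{h,r},1)$, and it is a bundle over $Y$ whose projection induces $p$. By the theorem of Farber, Geoghegan, and Sch\"utz, its restriction $\widehat Y_K$ to $K$ is homotopy equivalent to a complex with finite $k$-skeleton. So $\widehat Y_K \to \widehat Y$ is $k$-small.

Write $M(N_{h,r}) = \pi_k(\widehat Y,\widehat A)$, where by homotopy lifting we may take $\widehat A$ to lie over $A$. Enlarge $K$ so that it contains a based homotopy from the map $A \to A$ realizing $pj$ to the identity. For every $m$, the element $m^{-1}j_*p_*(m)$ is then trivial in $\pi_k(Y,K) \cong \pi_k(\widehat Y,\widehat Y_K)$. So it lies in the image of $\pi_k(\widehat Y_K,\widehat A)$, which is bounded by (S2).
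\end{proof}

\section{Proofs of the theorems}
\label{sec:proof}

In this section we prove the following statement by induction on $k$, and deduce the theorems of the introduction from it.

\begin{thm}
\label{thm:all}
If $h \geq k+2$ and $r \geq 0$, then $N_{h,r}$ is of type $\F_k$.
\end{thm}

The case $k=0$ is trivial. We fix $k \geq 1$ and $g \geq k+2$, and we assume the theorem for all smaller values of $k$. Then Proposition~\ref{prop:push} is available in each degree $d$ with $1 \leq d \leq k$, for all $h \geq d+1$. Let $Y$ be a $K(N_g,1)$ and let $M = M(N_g)$.

\subsection{Adding a handle}

\begin{lem}
\label{lem:vertex}
For each arc $a$, the map $K(N_a,1) \to Y$ is $k$-small.
\end{lem}

\begin{proof}
We may take $a$ to be the standard arc. Let $\iota : N_a \to N_g$ be the inclusion, and let $i = \iota j : N_{g-1} \to N_g$. By Proposition~\ref{prop:push} we have $\iota_* \sim i_*p_*$. By (S3), it therefore suffices to show that $i_*$ has bounded image.

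Write $c_f$ for conjugation by $f$. The elements $f \in G_g$ with $(c_f)_*i_* \sim i_*$ form a subgroup $\mathcal P$. If $f$ lies in the kernel of $p : G_a \to G_{g-1}$, then $c_f$ preserves $N_a$ and $pc_f = p$. So by Proposition~\ref{prop:push},
\[ (c_f)_*j_* \sim j_*p_*(c_f)_*j_* \sim j_*, \]
and $f \in \mathcal P$. By (P1), $\rho(\mathcal P)$ contains $u_{a,y}^4$ for all $y \in H_1(S_{g-1})$.

There are three marked points outside the disk supporting $j(G_{g-1})$. So there is an arc $b$ outside this disk that shares one endpoint with $a$, and by symmetry $u_{b,y}^4 \in \rho(\mathcal P)$. As $a \cdot b = \pm 1$, the relation \eqref{eq:heis} gives $t_y^{32} \in \rho(\mathcal P)$ for all $y \in H_1(S_{g-1})$. Since $g-1 \geq 2$, these powers generate a subgroup of finite index in $\Sp_{2g-2}(\Z)$, by a theorem of Mennicke \cite{mennicke}. So $G' = j^{-1}(\mathcal P)$ contains $N_{g-1}$ and has finite index in $G_{g-1}$.

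For $f \in G'$ we have $i_*(c_f)_* \sim (c_{j(f)})_*i_* \sim i_*$. Apply Lemma~\ref{lem:gen} to $N_{g-1} \leq G'$. Let $F \subset M$ be a finite set containing $i_*V_0$ and the error sets for these relations, as $f$ ranges over finitely many generators of $G'$ and their inverses. Then $i_*^{-1}\langle F\rangle$ is an invariant closed set containing $V_0$, so it is all of $M(N_{g-1})$.
\end{proof}

\subsection{Finitely many forests}

Let $\mathcal F$ be the complex of forests in $\overline S_g$. For an $N_g$-invariant subcomplex $D$, set $Y_D = (D \times \widetilde Y)/N_g$. We call $D$ \emph{cofinite} if it has finitely many $N_g$-orbits of simplices.

\begin{lem}
\label{lem:cofinite}
If $D$ is cofinite and $\dim D \leq k$, then the projection $Y_D \to Y$ is $k$-small.
\end{lem}

\begin{proof}
We induct on $d = \dim D$. The case $d=0$ is Lemma~\ref{lem:vertex}. For $d \geq 1$, the space $Y_D$ is obtained from $Y_{D^{(d-1)}}$ by attaching a copy of $\sigma \times (\widetilde Y/N_\sigma)$ for each orbit of $d$-simplices $\sigma$.

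Suppose first that no $d$-simplex of $D$ is a matching. Each such $\sigma$ has $d+1$ arcs and has a tree with at least two edges, so
\[ h(\sigma) \geq g-d \geq (k-d)+2. \]
By Lemma~\ref{lem:stab}(1) and the induction on $k$, the group $N_\sigma$ is of type $\F_{k-d}$. So, up to homotopy, we are attaching only finitely many cells of dimension at most $k$, and (S1) applies.

In general, let $\sigma$ be a $d$-simplex that is a matching. Then $N_\sigma = N_{h,d+1}$, where $h = g-d-1 \geq (k-d)+1$. Consider the subgroup $N_h \leq N_\sigma$. The map $\widetilde Y/N_h \to \widetilde Y/N_\sigma$ becomes $(k-d)$-connected after attaching finitely many cells to its source. This is clear if $d=k$. If $d<k$, we apply Proposition~\ref{prop:push} in degree $k-d$ once for each arc of $\sigma$. It shows that in this degree $M(N_\sigma)$ is the closure of a finite set and the image of $M(N_h)$, as required.

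Let $W$ be the space built like $Y_D$, but using $\sigma \times (\widetilde Y/N_h)$ for each orbit of $d$-dimensional matchings. By (S1), it suffices to show that $W \to Y$ is $k$-small.

The matching $\sigma$ has at least two arcs. Join two of them by a new arc $b$ that avoids the disk supporting $N_h$, so that $\sigma^+ = \sigma \cup \{b\}$ is a forest fixed by $N_h$. Apart from $\sigma$, no $d$-dimensional face of $\sigma^+$ is a matching. Form $D^+$ from $D$ by deleting the orbit of each such $\sigma$ and adding the orbits of the other proper faces of $\sigma^+$. Pushing $\sigma$ across $\sigma^+$, rel boundary, we see that $W \to Y$ factors through $Y_{D^+}$. The first case applies to $D^+$.
\end{proof}

\subsection{Transvections}

We now check the hypothesis of Theorem~\ref{thm:crit}. The multicurves in the following proof play the role of the complexes of cycles in \cite{BBM,BCM}.

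\begin{lem}
\label{lem:tame}
Let $x \in H_1(S_g)$ be nonzero, and let $t \in \rho(G_g)$ be a positive power of $t_x$. Then $\langle t \rangle$ is tame.
\end{lem}

\begin{proof}
The group $G_t = \rho^{-1}\langle t\rangle$ acts freely and properly on the Teichm\"uller space $\mathcal T$ of $\overline S_g$. A point $z \in \mathcal T$ gives an $s$-invariant complex structure on $S_g$. Integrating the harmonic form dual to $x$ from a fixed point of $s$, we obtain a map $\psi : S_g \to \R/\Z$ with $\psi s = -\psi$. Each component of a regular level set at a value other than $0$ or $1/2$ is disjoint from its image under $s$, so it projects to an even curve. The essential curves obtained in this way form a multicurve $C(z)$. The span of the lifts of its components contains $x$. Since regular level curves persist, $C(z') \supseteq C(z)$ for all $z'$ in a neighborhood of $z$. The assignment $z \mapsto C(z)$ is $G_t$-equivariant.

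Choose a $G_t$-invariant triangulation of $\mathcal T$ in which each simplex $\zeta$ lies in one of these neighborhoods. The multicurve $C(\zeta) = \bigcap_{z \in \zeta} C(z)$ then still has $x$ in the span of its lifts. Let $\mathcal F(\zeta) \subseteq \mathcal F$ be the complex of forests disjoint from $C(\zeta)$. We have $\mathcal F(\zeta) \subseteq \mathcal F(\zeta')$ when $\zeta \subseteq \zeta'$, and $x \in H_\sigma$ for each $\sigma \in \mathcal F(\zeta)$.

The complex $\mathcal F(\zeta)$ is the join of the complexes of forests in the complementary components of $C(\zeta)$. Each component has an even number of marked points, so at most $g+1$ of them have any. By Lemma~\ref{lem:forest}, the connectivity of $\mathcal F(\zeta)$ is at least $(2g+2)-(g+1)-2 = g-1$. So there is a $G_t$-equivariant map $\mathcal T^{(k)} \to \mathcal F^{(k)}$ that takes each $\zeta$ into $\mathcal F(\zeta)$.

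We may take $Y$ to be a cover of a $K(G_t,1)$, with $A \subset Y$. Composing the above map with an equivariant cellular map $\widetilde Y \to \mathcal T$, we obtain a $G_t$-equivariant map $\theta : \widetilde Y^{(k)} \to \mathcal F^{(k)}$. Let $\sigma$ be a simplex whose interior meets the image. It has at most $k+1 \leq g-1$ arcs, so $h(\sigma) \geq 1$. By Lemma~\ref{lem:stab}(2), a positive power of $t$ lies in $\rho(G_\sigma)$. In other words, the $G_t$-orbit of $\sigma$ is a finite union of $N_g$-orbits.

Now let $F \subset M$ be finite. Choose a finite subcomplex $K \subset Y^{(k)}$ containing $A$, disks representing the elements of $F$, and the homotopies that carry $t^{\pm1}A$ into $A$ and thereby define $\phi_{t^{\pm 1}}$. Let $W = \bigcup_{n \in \Z} t^nK$. The image $V$ of $\pi_k(W,A)$ in $M$ is a $\langle t\rangle$-invariant closed set containing $F$. By the previous paragraph, $\theta$ maps the preimage of $W$ into a cofinite subcomplex $D$. So the inclusion $W \to Y$ factors through $Y_D$, and it is $k$-small by Lemma~\ref{lem:cofinite}. By (S2), the set $V$ is bounded.
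\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The group $G_g$ and the arithmetic group $\rho(G_g)$ are of type $\F_\infty$, and $g \geq 3$. By Lemma~\ref{lem:tame} and Theorem~\ref{thm:crit}, the group $N_g$ is of type $\F_k$. If $M(N_{g,r-1})$ is bounded, then so is $M(N_{g,r})$, by Proposition~\ref{prop:push}. So every $N_{g,r}$ is of type $\F_k$. As $g \geq k+2$ was arbitrary, this completes the induction.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:main} and~\ref{thm:burau}]
By Theorem~\ref{thm:all}, the group $\SI(S_g) = N_g$ is of type $\F_{g-2}$. By \cite[Main Theorems 1 and 2]{BCM}, its homology is infinitely generated in degree $g-1$ and vanishes in higher degrees. Theorem~\ref{thm:main} follows.

For $g \geq 2$, the kernel of the reduced Burau representation at $t=-1$ is isomorphic to $N_g \times \Z$ when $n = 2g+1$ and to $N_{g,1} \times \Z$ when $n=2g+2$ \cite[Section 5]{BCM}. Both groups are of type $\F_{g-2}$ by Theorem~\ref{thm:all}. Both retract onto $N_g$, so neither has finitely generated homology in degree $g-1$. Finally, $k \leq g-2$ if and only if $n \geq 2k+5$.
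\end{proof}

\end{document}
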